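\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\title[Generalized theta functions in bounded degree]{The ring of generalized theta functions is presented in degrees independent of the curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\amp}{amp}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Pic}{Pic}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\RG{R\Gamma}
\def\cO{\mathcal{O}}
\def\cL{\mathcal{L}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
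\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\fB{\mathfrak{B}}
\def\fH{\mathfrak{H}}
\def\fS{\mathfrak{S}}
\def\fT{\mathfrak{T}}
\def\fU{\mathfrak{U}}
\let\eps\varepsilon

\begin{document}

\begin{abstract}
Let $R$ be the homogeneous coordinate ring of the moduli space of semistable bundles of rank $r$ and fixed determinant on a smooth complex curve. We show that the generators and relations of $R$ have degrees bounded in terms of $r$ alone, and that the higher syzygies are bounded in the same way. The bounds hold for every curve of every genus $g\ge2$. Consequently a power of the theta bundle depending only on $r$ and $p$ satisfies Green's property $N_p$. In particular, a power depending only on $r$ embeds the moduli space as a projectively normal intersection of quadrics.

The proof compares the diagonal of the stack of bundles with the stack of all maps between two bundles. It uses Teleman's Borel--Weil--Bott theorem, an induction on the rank, and classical invariant theory.
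\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $C$ be a smooth projective complex curve of genus $g\ge2$, let $r\ge 2$, and let $\Lambda$ be a line bundle of degree $e$ on $C$. Let $M=SU_C(r,\Lambda)$ be the moduli space of semistable bundles of rank $r$ and determinant $\Lambda$. Its Picard group has an ample generator $\Theta$ \cite{DN}, and
\[
R=\bigoplus_{k\ge0}H^0(M,\Theta^k)
\]
is the \emph{ring of generalized theta functions}.

Howard, Millson, Snowden and Vakil \cite{HMSV8,HMSV} found the equations of the moduli space of $n$ points on the line, which is a moduli space of rank two parabolic bundles in genus zero. Although the dimension grows with $n$, the degrees of the equations do not. Their model case $n=8$ is the singular locus of an invariant cubic, much as the Kummer variety of a non-hyperelliptic genus three curve is the singular locus of the Coble quartic $SU_C(2,\cO)$ \cite{NR}. It is natural to ask whether the same uniformity holds when the genus grows. We show that it does, in every rank.

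Our main theorems are as follows. Note that $M$ has dimension $(r^2-1)(g-1)$.

\begin{theorem}\label{main}
For all $r$ and $p$ there is an integer $\tau(r,p)$ such that, for every $C$ and $\Lambda$, the graded vector space $\Tor^R_p(\C,\C)$ vanishes in degrees greater than $\tau(r,p)$. In particular $R$ is generated in degrees at most $\tau(r,1)$, with relations in degrees at most $\tau(r,2)$.
\end{theorem}

Recall that an ample line bundle satisfies $N_0$ if its section ring is generated in degree one, $N_1$ if in addition the relations are generated by quadrics, and $N_p$ if the resolution over the polynomial ring is linear for $p$ steps.

\begin{theorem}\label{main2}
For all $r$ and $p$ there is an integer $m(r,p)\ge1$ such that, for every $C$ and $\Lambda$, the bundle $\Theta^m$ satisfies $N_p$ whenever $m$ is a positive multiple of $m(r,p)$.
\end{theorem}

In the coprime case, normal generation needs no divisibility.

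\begin{theorem}\label{main3}
There is an integer $k(r)$ such that $\Theta^k$ satisfies $N_0$ for all $k\ge k(r)$, all $C$, and all $\Lambda$ of degree prime to $r$.
\end{theorem}

\begin{remark}
The dependence on $r$ cannot be removed. Take $\Lambda=\cO$ and fix $g$ and $k$. The Verlinde formula gives $\dim R_k=(r/k)^g\,h^0(SU_C(k,\cO),\Theta^r)$, which grows like $r^{k^2(g-1)+1}$. For $a+b=k$ with $a,b\ge1$, the dimension of $R_a\otimes R_b$ grows more slowly. So $R$ needs a generator of degree $k$ once $r$ is large.

We have not computed the constants in the theorems, and those given by the proof would be far from optimal. We also do not allow marked points, so our results do not contain those of \cite{HMSV8,HMSV}.
\end{remark}

\subsection{Earlier work on this ring}

In rank one the analogue of $M$ is the Jacobian, and dimension-free bounds are known for all abelian varieties; see \cite{Pa}. In higher rank, bounds depending only on $r$ are known for base point freeness \cite{PR} and very ampleness \cite{EP}. See \cite{Po2} for a survey of effective results, and also the recent preprint \cite{LB}. These properties do not control the generators of $R$, and general theorems on syzygies such as \cite{EL} give bounds that grow with $\dim M$.

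The closest results concern rank two and a \emph{general} curve. Laszlo \cite{La} and Popa \cite{Po1} obtained surjectivity of multiplication maps with bounds growing with $g$. Abe \cite{Abe} proved that $SU_C(2,\cO)$ is projectively normal. Manon \cite{Ma1} showed that the algebra of $\mathrm{SL}_2$ conformal blocks is generated in levels at most two, with relations in levels at most four, and he treated generators for $\mathrm{SL}_3$ in genus zero and one \cite{Ma2}. The proofs of Abe and Manon use degeneration, so they do not reach special curves, where the answer can change: $R_1$ fails to generate $R_2$ if $C$ has a vanishing thetanull \cite{Be}. We know of no earlier genus-independent bound on the generators in rank at least three, even for a general curve.

\subsection{Outline of the proof of Theorem~\ref{main}}

Multiplication in $R$ is restriction to the diagonal. On the stack of pairs of bundles $(X,Y)$, we realize the diagonal as the open locus of isomorphisms in the stack of all maps $X\to Y$. We must then bound the degrees in which the complement has local cohomology.
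\begin{enumerate}
\item The local cohomology along the zero map is an integral over roughly $r^2(g-1)$ points of $C$, shifted down by the same amount. By Teleman's theorem the genus cancels (\S\ref{s:review}).
\item The other strata involve the kernel, image and cokernel, which have smaller rank. We separate these three bundles using the result on the diagonal in smaller rank (\S\S\ref{s:setup}--\ref{s:strata}).
\item What remains is the cohomology of stacks of extensions. We bound it by viewing these as open sets in other stacks of maps, and this closes the induction (\S\ref{s:induct}).
\item It follows that multiplication is surjective after inserting a representation of bounded size at one point of $C$. Invariant theory removes the insertion (\S\S\ref{s:mult}--\ref{s:fin}).
\end{enumerate}

Several of the tools are borrowed. Compactifying the diagonal by degenerate maps is an idea of Drinfeld; see \cite{Sch}, and \cite{BDF} for a version in GIT. Computing local cohomology by weights follows Teleman--Woodward \cite{TW} and Halpern-Leistner \cite{HL}. The passage from extensions to maps in step (3) is in the spirit of Thaddeus \cite{Th}.

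\section{Review of the stack of bundles}\label{s:review}

\subsection{Notation}

Fix a point $o\in C$ and a square root $\kappa$ of the canonical bundle $\omega$. Let $\Bun_{n,e}$ be the stack of bundles of rank $n$ and degree $e$, and let $\fB$ denote a product of at most six such stacks. We write $X,Y,\ldots$ for the universal bundles, $X_z$ for the fibre at $z\in C$, and $\mu(X)$ for the slope. Functors are derived unless stated otherwise.

For a complex $\cF$, put
\[
\amp\cF=\sup\{q: H^q(\cF)\ne0\},
\]
where $H^q$ is hypercohomology. A complex is \emph{built from} a list of complexes if it is obtained from them by finitely many extensions and direct summands, without further shifts. Its $\amp$ is then at most the supremum of theirs.

An \emph{insertion of length $w$} is a tensor product of $w$ bundles of the form $X_z$ or $X_z^*$. The bundle attached to an irreducible representation of $\mathrm{GL}_n$ of highest weight $\nu$ is a summand of an insertion of length $|\nu|=\sum|\nu_i|$.

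Put $\lambda(X)=\det\RG(C,X\otimes\kappa)^{-1}$. A \emph{polarization of level $a$} is a line bundle
\[
\cL=\lambda(X)^a\otimes\bigotimes_z(\det X_z)^{m_z},
\]
where the $m_z$ are arbitrary integers, almost all zero. A polarization on $\fB$ is an external product of these.

We call the weight of the scalar automorphisms of a bundle its \emph{charge}. If $X$ is filtered and $A$ is one of the subquotients, then $\cL$ has charge
\[
\Big(\sum m_z\Big)\rk A-a\deg A
\]
on $A$. A complex with non-zero charge on some factor of $\fB$ has no cohomology. Replacing $X$ by $X(do)$ carries polarizations to polarizations of the same level and charge.

\smallskip
\noindent\textit{Convention on constants.} Through \S\ref{s:induct}, all ranks are at most $r$ and all levels lie in an interval $[k,\gamma k]$. The constants in $O(\cdot)$, $\lesssim$ and $\gg$, and the small constant $\eps>0$, depend only on $r$ and $\gamma$. They never depend on $C$ or on the degrees. We always assume $k\gg1$. Every statement is made for all $\gamma$, so we may divide $k$ by a constant when necessary.

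\subsection{Teleman's theorem}

We use the following part of the main theorem of \cite{Te}. Attach irreducible representations of $\mathrm{SL}_n$ with highest weights $\nu_z$ to distinct points $z$. On the stack of $\mathrm{SL}_n$-bundles, their tensor product with $\lambda^a$, $a\ge0$, has no cohomology outside the degree
\[
\sum_z\ \sum_{\alpha>0}\left\lfloor\frac{\langle\nu_z+\varrho,\alpha\rangle}{a+n}\right\rfloor ,
\]
where $\varrho$ is half the sum of the positive roots. For $a>0$ the inner sum is at most $n^2|\nu_z|/a$.

Write $H(X,Y)=\RG(C,X^*\otimes Y)$, a perfect complex on $\fB$.

\begin{lemma}\label{teleman}
Let $\cL$ be a polarization, possibly tensored with $\det H(X,Y)$ for two distinct factors of $\fB$. Let $I$ be an insertion with $w_z$ factors at $z$. Then
\[
\amp(\cL\otimes I)\le\sum_z\lfloor 2r^2w_z/k\rfloor .
\]
\end{lemma}

\begin{proof}
Cover each $\Bun_{n,e}$ by the product of the Jacobian and the stack of bundles with a given determinant, using tensor product. The structure sheaf is a summand of the pushforward of the structure sheaf of the cover, so we may work on the cover. There $\cL\otimes I$ is an external product.

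If $X$ and $Y$ have ranks $x,y$ and levels $a,b$, the factor $\det H(X,Y)$ lowers the levels to $a-y$ and $b-x$, which are at least $k/2$. On the two Jacobians it changes the class $ax\vartheta_1+by\vartheta_2$ by $-xy$ times the pullback of the principal polarization $\vartheta$ under the difference map. The result is ample when $a>2y$ and $b>2x$. So the Jacobians contribute no higher cohomology.

Finally, a Hecke correspondence at a new point reduces the case of a given determinant to that of trivial determinant. It inserts $a$ times a fundamental weight, which contributes zero to Teleman's sum.
\end{proof}

\subsection{Families}

Let $S$ be a smooth projective variety and let $\cG$ be a perfect complex on $\fB\times S$. Suppose that the cocharacter $\xi$ of a Harder--Narasimhan stratum acts on $\cG$ with weights growing at most linearly in $\xi$. Then for $\cL$ as in Lemma~\ref{teleman}, the pushforward of $\cL\otimes\cG$ to $S$ is bounded and coherent, and only finitely many strata contribute to it. This is proved in \cite[\S1]{TW}. It is stated there for products of universal bundles, and the proof uses only linear growth.

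Every family below is of this form, since its fibres are made from insertions of bounded length. We may therefore use the K\"unneth formula and base change. Nakayama's lemma gives
\begin{equation}\label{fibre}
\amp(\cL\otimes\cG)\le\max_q\big(q+\dim\{s\in S:\amp(\cL\otimes\cG_s)\ge q\}\big).
\end{equation}

Say that $\cF$ has \emph{type $(w,q)$} if it is built from complexes $p_*\mathcal I[m]$ of the following kind. The map is $p:\fB\times C^t\to\fB$, we have $t-m\le q$, and $\mathcal I$ is a line bundle from $C^t$ times a family of insertions of length at most $w$, placed at fixed points or at the coordinates of $C^t$. By \eqref{fibre}, in an upper bound for $\amp$ we may replace such a factor $\cF$ by an arbitrary insertion of length at most $w$, provided we add $q$. We call this \emph{opening $\cF$ at cost $q$}.

\subsection{Three complexes}

Let $\chi$ be the rank of $H(X,Y)$. Define
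\begin{gather*}
P^w(X,Y)=\Sym^w\big(H(X,Y)^\vee\big),\qquad Q^u(X,Y)=\Sym^uH(X,Y\otimes\omega),\\
Z^i(X,Y)=\Sym^{-\chi-i}H(X,Y)\otimes\det H(X,Y)[-\chi].
\end{gather*}
Negative symmetric powers are zero. The charges on $X$ are $w$, $-u$ and $i$ respectively, and the charges on $Y$ are the opposites.

These have the following meanings. Let $\fT$ be the derived stack of maps $X\to Y$, that is, the total space of $H(X,Y)$. The pushforward of $\cO_\fT$ to $\fB$ is $\bigoplus P^w$, and that of its local cohomology along the zero section is $\bigoplus Z^i$. In particular there is a map $Z^w\to P^w$. By Serre duality, $\bigoplus Q^u$ is the pushforward of the structure sheaf of the stack of extensions $0\to X\to E\to Y\to0$.

Each $\Sym^jH(X,Y)$ is a summand of $H(X,Y)^{\otimes j}$, which is a pushforward from $C^j$. Also $H(X,Y)^\vee=H(Y,X\otimes\omega)[1]$. So $Q^u$ has type $(2u,u)$ and $P^w$ has type $(2w,0)$.

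\begin{lemma}\label{good}
Let $\cL$ be a polarization and $I$ an insertion of length at most $W$. For all $w$ and $i$,
\[
\amp(\cL\otimes I\otimes P^w)\le O(W/k),\qquad
\amp(\cL\otimes I\otimes Z^i)\le-i+O(W/k).
\]
\end{lemma}

\begin{proof}
Consider a family over $C^j$ that adds to $I$ two factors at each of the $j$ moving points. Stratify $C^j$ by the coincidences of the moving points with each other and with the points of $I$. On a stratum of codimension $c$, at most $2c$ moving points take part in a coincidence. The others contribute zero in Lemma~\ref{teleman}. So the fibres have $\amp$ at most
\[
2r^2(W+4c)/k\le c+O(W/k).
\]
By \eqref{fibre} the family has $\amp\le j+O(W/k)$. For $P^w$ we have $j=w$ and a shift by $w$. For $Z^i$ we have $j=-\chi-i$ and a shift by $-\chi$.
\end{proof}

\section{The three estimates --- set-up}\label{s:setup}

Sections \ref{s:setup}--\ref{s:induct} are devoted to the following proposition. When $X$ and $Y$ have the same rank and degree, the locus of isomorphisms in $\fT$ is an open copy of $\Bun_{n,e}$, mapping to $\fB$ by the diagonal.

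\begin{proposition}\label{three}
Let $X,Y$ have ranks $x,y$, and put $\Delta=\mu(X)-\mu(Y)$. Let $\cL$ be a polarization of levels $a,b$, and let $I$ be an insertion of length at most $W$.
\begin{itemize}
\item[(E1)] If $|w|\le W$, $\Delta\ge1$ and $k\Delta\gg W$, then
\[
\amp\big(\cL\otimes I\otimes\operatorname{cone}(Z^w\to P^w)\big)\le-\eps k\Delta .
\]
\item[(E2)] Suppose $x=y$ and $\Delta=0$, and let $\cL$ have charge $-w\le0$ on $X$. Then the fibre of the restriction map
\[
\RG(\fT,\cL\otimes I)\to\RG(\Bun_{x,e},\cL\otimes I)
\]
has $\amp\le-\eps w+O(W+1)$. If $k\gg W$, then $W$ may be replaced in this bound by the number of factors of $I$ that come from $X$.
\item[(E3)] If $x+y\le r$, $a\ge2b$ and $u\le W$, then
\[
\amp(\cL\otimes I\otimes Q^u)\le O(1+W/k+|\Delta|).
\]
\end{itemize}
\end{proposition}

The proof is by induction on the ranks. In this section we derive two consequences that will be used in the inductive step. The first separates two complexes that depend on a common bundle.

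\begin{lemma}\label{split}
Assume {\rm(E2)} in rank $n$. Let $\cF,\cF'$ have type $(W,W)$ on $\Bun_{n,e}\times\fB'$, with $W\ge1$, and let $\cL$ be a polarization of level $a+b$ on the first factor. Then
\[
\amp(\cL\otimes\cF\otimes\cF')\le\max\Big(-W,\ \sup\amp\big(\cL'\otimes I\otimes\cF(X)\otimes\cF'(Y)\big)\Big).
\]
The right side is computed on $\Bun_{n,e}\times\Bun_{n,e}\times\fB'$, with $\cF$ and $\cF'$ using different copies $X$ and $Y$ of the universal bundle. The supremum is over polarizations $\cL'$ with levels $a,b$ on these copies and unchanged on $\fB'$, and over insertions $I$ of length $O(W)$.
\end{lemma}

\begin{proof}
Choose $\cL'$ restricting to $\cL$ on the diagonal. After multiplying by a power of $\det Y_o\otimes(\det X_o)^{-1}$, we may assume its charge on $X$ is $-w$, with $W\ll w\lesssim W$. Restrict $\cL'\otimes\cF(X)\otimes\cF'(Y)$ from $\fT\times\fB'$ to the locus of isomorphisms.

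To bound the fibre of this restriction, open $\cF$ and $\cF'$, and apply (E2) together with Lemma~\ref{teleman} on $\fB'$. The result is $-\eps w+O(W)\le-W$. The cohomology on $\fT\times\fB'$ is a sum of terms with an extra factor $P^j(X,Y)$. By charge, only $j\lesssim W$ contribute. Open $P^j$ at cost zero.
\end{proof}

The second consequence treats the configuration that arises on a stratum of $\fT$. Write $i_+=\max(i,0)$.

\begin{lemma}\label{triangle}
Let $A,B,D$ be the universal bundles on three factors. Assume {\rm(E1)} for the ranks of $(A,D)$, {\rm(E2)} for each of the three ranks, and {\rm(E3)} for the ranks of $(A,B)$ and of $(B,D)$. Suppose $W\ge k$ bounds $|i|$, $u$, $v$, the length of $I$, and $k$ times the differences of the three slopes. Then
\[
\amp\big(\cL\otimes I\otimes Z^i(A,D)\otimes Q^u(A,B)\otimes Q^v(B,D)\big)\le-i_++O(W/k).
\]
\end{lemma}

\begin{proof}
Choose an integer $d$ with $W/k\ll d\lesssim W/k$, and put $D'=D(-do)$. Then $\mu(A)-\mu(D')\ge d/2$. The cone of $H(A,D')\to H(A,D)$ is a bundle of rank $\rho=d\rk A\rk D$, filtered by copies of $A_o^*\otimes D_o$. Since $k\gg1$ we have $\rho\le W$. Taking symmetric powers and determinants, we see that $Z^i(A,D)$ is built from complexes
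\[
Z^j(A,D')\otimes I'[-\rho],\qquad j=i+\rho+t,\quad t\ge0,
\]
where $I'$ is an insertion of length $2(t+\rho)$.

If $t\ge10W$, open $Q^u$ and $Q^v$ and use Lemma~\ref{good}. This gives the bound
\[
-i-t+2W+O((t+W)/k)\le-W.
\]

Now let $t<10W$. All lengths that occur from here on are $O(W)$, with constants that do not depend on the choice of $d$. So we may assume $d$ is large enough for (E1) to apply and to give bounds below any required multiple of $-W$. Opening $Q^u$ and $Q^v$, we see from (E1) that replacing $Z^j$ by $P^j$ introduces an error with $\amp\le-W$. If $j<0$ then $P^j=0$ and we are done. Otherwise $j\ge i_+$.

Apply Lemma~\ref{split} to $A$, $B$ and $D$ in turn. Give level $\lfloor k/5\rfloor$ to the copy of $A$ in $P^j$, to the copy of $B$ in $Q^u$, and to the copy of $D$ in $Q^v$. The errors have $\amp\le-W+\rho$. What is left is an external product of $P^j$, $Q^u$ and $Q^v$, each twisted by a polarization and an insertion of length $O(W)$. Our choice of levels lets us apply (E3) to the last two, which contribute $O(W/k)$. By (E1) and Lemma~\ref{good}, the first contributes at most $\max(-j+O(W/k),-W)$. Since $\rho\lesssim W/k$, the lemma follows.
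\end{proof}

\section{Interlude: the strata of the stack of maps}\label{s:strata}

Here $X$ and $Y$ have arbitrary ranks $x$ and $y$. For a non-zero map $\phi:X\to Y$, put
\[
A=\ker\phi,\quad B=\operatorname{im}\phi,\quad B'=\text{the saturation of }B,\quad T=B'/B,\quad D=Y/B'.
\]
Let $s$ be the rank of $B$ and $\ell$ the length of $T$.

\subsection{Local cohomology}

Fixing $s$, $\deg B$ and $\deg B'$ defines a smooth stack $S$. It parametrizes a subbundle $A\subset X$, a subbundle $B'\subset Y$, and an injection $X/A\to B'$. Let $\fH$ be the stack of quadruples $(A,B\subset B',D)$. Then $S$ is the stack of pairs of extensions over $\fH$, so the pushforward of $\cO_S$ to $\fH$ is
\[
\bigoplus_{u,v} Q^u(A,B)\otimes Q^v(B',D).
\]

The tangent complex of $\fT$ is $\RG$ of $[\mathcal End\,X\oplus\mathcal End\,Y\to\mathcal Hom(X,Y)]$, placed in degrees $-1,0$. That of $S$ is $\RG$ of the subcomplex formed by the endomorphisms preserving $A$ and $B'$, and by $\mathcal Hom(B,B')$. The quotient complex has injective differential. Computing its cokernel, we find that the normal complex $\cN$ of $S\to\fT$ has a filtration with pieces
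\begin{equation}\label{normal}
H(A,D),\qquad \Hom(A,T),\qquad \Ext^1(T,D).
\end{equation}
The last two are vector bundles, of ranks $(x-s)\ell$ and $(y-s)\ell$.

In particular $S\to\fT$ is unramified, and it is injective on points. On the locus of maps of rank $s$, the degree of $B$ can only drop under specialization, and that of $B'$ can only rise. Properness of the Quot schemes of $X$ and $Y^*$ shows that $S$ is closed in the open set obtained by removing the maps of smaller rank and those of rank $s$ with smaller $\deg B$ or larger $\deg B'$. So the stacks $S$, together with the zero section, stratify $\fT$.

The local cohomology of $\cO_\fT$ along $S$ has a canonical increasing exhaustive filtration with pieces
\begin{equation}\label{pole}
\Sym^j\cN\otimes\det\cN[-\rk\cN],\qquad j\ge0 .
\end{equation}
This is the filtration by derived infinitesimal neighbourhoods \cite[Ch.~9, \S5]{GR}; compare \cite{HL}. Locally $\fT$ is the derived zero locus of a section of a bundle on a smooth space containing $S$. The filtration is then the one on the Koszul complex of the local cohomology of that space by order of pole, shifted by exterior degree.

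Now twist by $\cL\otimes I$, where $\cL$ has levels $a,b$ and $I$ has length at most $W$. Filter $I$ by insertions in $A,B,B',D$, filter $\cN$ by \eqref{normal}, and push forward to $\fH$. We obtain \emph{terms}
\begin{multline}\label{term}
\cL\otimes\operatorname{gr}I\otimes Z^i(A,D)\otimes Q^u(A,B)\otimes Q^v(B',D)\\
\otimes\Sym^{j_1}\Hom(A,T)\otimes\Sym^{j_2}\Ext^1(T,D)\otimes\det{}[-(x+y-2s)\ell],
\end{multline}
where $\det$ is the product of the determinants of the two bundles. If $A=0$ or $D=0$, then $i=0$.

Let $\cL$ have charge $-w_X$ on $X$ and $w_Y$ on $Y$. Put
\[
\beta=\deg B-s\mu(X),\qquad\beta'=\deg B'-s\mu(Y)=\beta+\ell+s\Delta .
\]
The charge of $\cL$ is $a\beta-(1-s/x)w_X$ on $A$, and $b\beta'+(1-s/y)w_Y$ on $D$. Let $\iota_A,\iota_D$ be the charges of $\operatorname{gr}I$. A term has no cohomology unless its charges on $A$ and $D$ vanish, that is, unless
\begin{align}
i&=u+j_1+(x-s)\ell-a\beta+(1-s/x)w_X-\iota_A,\label{eqA}\\
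i&=v+j_2+(y-s)\ell+b\beta'+(1-s/y)w_Y+\iota_D.\label{eqD}
\end{align}
We keep only such terms. Dividing the equations by $a$ and $b$ and adding gives
\begin{equation}\label{eqsum}
\Big(\frac1a+\frac1b\Big)i\ \ge\ \frac{u+j_1}a+\frac{v+j_2}b+\ell+s\Delta
+\frac{(x-s)w_X}{xa}+\frac{(y-s)w_Y}{yb}-\frac Wk .
\end{equation}

There are two points about convergence. First, $i$ is bounded above on each stratum, so only finitely many terms survive. The remaining pieces of \eqref{pole} have no cohomology over any quasi-compact open subset of $\fH$, and can be discarded. Second, there are infinitely many strata. But for each $s$, the locus of maps of rank $s$ is an increasing union of open sets containing finitely many strata, and the inverse limit adds at most one to $\amp$. So the local cohomology along a union of non-zero strata has $\amp$ at most one more than the supremum over their terms.

\subsection{Removing the torsion}

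In the next lemma the base may be a product of stacks of bundles carrying $A,B',D$, or a stack of extensions over such a product. We let $\fH$ be the stack of subsheaves $B\subset B'$ of colength $\ell$ over this base.

\begin{lemma}\label{hecke}
Let $\cG$ be pulled back from the base. Let $\mathcal K$ be the tensor product of a polarization in $B$ of level $a$ with $w$ bundles, each of which is $B_z$, $B_z^*$, $\Hom(A,T)$, $\Hom(A,T\otimes\omega)$ or $\Ext^1(T,D)$. Then
\[
\amp(\cG\otimes\mathcal K)\le s\ell+\sup\amp(\cG\otimes\cL'\otimes I').
\]
Here the right side is computed on the base, $\cL'$ is the corresponding polarization in $B'$, and $I'$ runs over insertions with the following factors:
\begin{itemize}
\item at most $w+a\ell+O(\ell)$ factors from $B'$;
\item one factor $A_z^*$ for each $\Hom$;
\item one factor $D_z$ for each $\Ext$, with at most $\ell$ distinct points $z$.
\end{itemize}
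\end{lemma}

\begin{proof}
Pull back to the stack of chains $B=B_0\subset\dots\subset B_\ell=B'$ with quotients of length one. It is proper and generically finite over the smooth stack $\fH$, so the original cohomology is a summand of the new one. By \eqref{fibre}, we may fix the supports $z_1,\dots,z_\ell$ of the quotients, at cost $\ell$. What remains is a tower of $\ell$ bundles with fibre $\mathbb P^{s-1}$, with tautological quotient lines $\sigma_j=B_j/B_{j-1}$.

The $\Hom$ factors are filtered by the bundles $A_{z_j}^*\otimes\sigma_j$, and the $\Ext$ factors by the bundles $\sigma_j^{-1}\otimes D_{z_j}$. The polarization is $\cL'\otimes\bigotimes\sigma_j^a$. The fibre of $B_{j-1}$ at $z_j$ is an extension of $\ker((B_j)_{z_j}\to\sigma_j)$ by $\sigma_j$, and its other fibres are those of $B_j$.

Push forward down the tower, starting with $j=1$. By Bott's theorem, an irreducible homogeneous bundle of weight $\nu$ on $\mathbb P^{s-1}$ has cohomology in a single degree at most $s-1$, with highest weight of norm $|\nu|+O(1)$. So each step costs at most $s-1$ and increases the total length by $O(1)$.
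\end{proof}

\begin{lemma}\label{stratum}
Suppose $0<s<\min(x,y)$, and that the assumptions of Lemma~\ref{triangle} on the ranks hold for $(x-s,s,y-s)$. Put
\[
\Omega=k+W+|w_X|+|w_Y|+k|\Delta|.
\]
Then each term \eqref{term} has $\amp\le-i_+/2+O(\Omega/k)$.
\end{lemma}

\begin{proof}
Let $W'=\Omega+i_+$. By \eqref{eqsum}, all of $|i|,u,v,j_1,j_2$ and $k\ell$ are $O(W')$. By \eqref{eqA} and \eqref{eqD}, so are $k|\beta|$ and $k|\beta'|$. Hence the slopes of $A,B',D$ differ by $O(W'/k)$.

The complex $Q^u(A,B)$ is built from the complexes
\[
Q^{u-t}(A,B')\otimes{\textstyle\bigwedge^t}\Hom(A,T\otimes\omega)[-t],\qquad t\le(x-s)\ell .
\]
By Lemma~\ref{hecke}, at cost $O(\ell)$ we reach the situation of Lemma~\ref{triangle} for $A,B',D$, with levels $a,a+b,b$ and all parameters $O(W')$. This gives the bound $-i_++O(W'/k)$. The contribution $O(i_+/k)$ is at most $i_+/2$, because $k\gg1$.
\end{proof}

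\section{The three estimates --- completion of proof}\label{s:induct}

We prove Proposition~\ref{three} by induction on $n\le r$. Assume (E1) and (E2) when $x,y<n$, and (E3) when $x+y<n$. We first prove (E3) for $x+y=n$, by induction on $x$. We then prove (E1) and (E2) for $x,y\le n$.

\begin{proof}[Proof of {\rm(E3)}]
Replace $W$ by $k+W+k|\Delta|$, so that the goal is the bound $O(W/k)$. We may assume that $\cL$ has charge $O(W)$ on $Y$, since otherwise there is no cohomology.

\emph{Step 1: increasing the slope of $Y$.} Choose $d$ with $W/k\ll d\lesssim W/k$. The complex $Q^u(X,Y)$ is built from complexes $Q^{u-t}(X,Y(do))\otimes I'[-t]$, with $t\le xyd$ and $I'$ of length $2t\le W$. Rename $Y(do)$ as $Y$. At cost $O(W/k)$ we may thus assume that
\[
W\ll k(\mu(Y)-\mu(X))\lesssim W .
\]

Let $\fU$ be the stack of extensions $0\to X\to E\to Y\to0$. Only one of the complexes $Q^u$ has the right charge, so the cohomology to be bounded is $\RG(\fU,\cL\otimes I)$. The bundle $Y_z^*$ is a summand of $Y_z^{\otimes(y-1)}\otimes(\det Y_z)^{-1}$, and $Y_z$ is built from $E_z$ and $X_z[1]$. Also $\lambda$ and $\det$ are multiplicative in exact sequences. We may therefore assume that $\cL$ is a polarization in $X$ and $E$, of levels $a-b$ and $b$, and that $I$ is an insertion in $X$ and $E$ of length $O(W)$.

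To such data we attach four numbers. Let $w$ be the charge of $\cL$ on $E$, and let $\delta$ be the charge on the quotient $Y$ of the $E$-factor of $\cL$. Let $t$ be the number of factors $E_z^*$ in $I$, and put $\pi=t-\delta$. We have
\begin{equation}\label{gap}
\frac wn-\frac\delta y=b\big(\mu(Y)-\mu(E)\big)=\frac{bx}y\big(\mu(E)-\mu(X)\big).
\end{equation}
At present $\delta$ and $\pi$ are $O(W)$, and $W\ll w\lesssim W$. If $\pi<0$ there is no cohomology on $\fU$, because every graded piece of $\cL\otimes I\otimes Q^u$ then has positive charge on $Y$.

The stack $\fU$ is the open stratum of the stack $\fT$ of maps $X\to E$. So it suffices to bound the cohomology of $\fT$ and the local cohomology along the other strata.

\emph{Step 2: injective maps with torsion in the cokernel.} Consider a stratum with $s=x$ and $\ell\ge1$. It parametrizes $X\subset X'\subset E$, and it lies over the stack $\fU'$ of extensions $0\to X'\to E\to D\to0$. Its normal bundle is $\Ext^1(T,D)$. Apply Lemma~\ref{hecke} over $\fU'$ to the $j$th piece of \eqref{pole}, and put $f=j+y\ell$. At cost $O(\ell)$ we get an insertion on $\fU'$, with $f+O(k\ell)$ new factors from $X'$ and $f$ new factors $D_z$. The latter lie over at most $\ell$ points.

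We remove the factors $D_z$ as follows. Each is a summand of
\[
(D_z^*)^{\otimes(y-1)}\otimes\det E_z\otimes(\det X'_z)^{-1},
\]
and we absorb the determinants into the polarization. Next, for any $m$, the bundle $(D_z^*)^{\otimes m}$ is built from complexes
\[
(X'_z)^{\otimes m'}\otimes(E_z^*)^{\otimes(m+m')}[-q],\qquad 0\le m'\le xy,\quad q\le xy .
\]
To see this, use the Koszul resolution of the diagonal of the Grassmannian of $E_z$ by the bundles $\bigwedge^{m'}(X'_z\boxtimes D_z^*)$, as in \cite{Ka}. By Bott's theorem, the cohomology of $(D_z^*)^{\otimes(m+m')}$ on the Grassmannian is a sum of summands of $(E_z^*)^{\otimes(m+m')}$. We apply this once at each of the at most $\ell$ points.

At total cost $O(\ell)$ we have now reached data on $\fU'$ of the same kind as in Step 1. Their invariants satisfy
\[
w'=w+nf,\qquad\delta'=\delta+b\ell+yf,\qquad t'\le t+(y-1)f+xy\ell .
\]
Put $\rho=k\ell+f$. Then $\pi'\le\pi-\rho/2$ and $w\le w'\le w+n\rho$, and the length of the insertion has grown by $O(\rho)$. The cost was $O(\rho/k)$.

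\emph{Step 3: iteration.} Repeat Step 2 on $\fU'$, and so on, discarding all data with $\pi<0$. Along any sequence of repetitions, the sum of the numbers $\rho$ is at most twice the original $\pi$, and so is $O(W)$. Thus the process terminates, with total cost $O(W/k)$.

Throughout the process, $\pi$, $|\delta|$ and the length of $I$ are $O(W)$, with constants independent of the choice of $d$. Hence $w$ always exceeds the length of $I$, and $w\lesssim W$. By \eqref{gap} we have $k|\mu(E)-\mu(X)|\lesssim W$. The charge of $\cL$ on $X$ is $O(W)$ as well, since otherwise there is no cohomology.

It remains to bound three other contributions at each stage. The cohomology of $\fT$ has $\amp\le O(W/k)$ by Lemma~\ref{good}. The zero section contributes $Z^i(X,E)$, and here $i\ge0$ because $w$ exceeds the length of $I$. So Lemma~\ref{good} again gives $O(W/k)$. Finally there are the strata with $0<s<x$. Their ranks $x-s$, $s$ and $n-s$ are all less than $n$, and (E3) is known by induction for $(x-s,s)$ and for $(s,n-s)$. So Lemma~\ref{stratum} applies, with $\Omega\lesssim W$, and gives $O(W/k)$.
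\end{proof}

We now know (E3) whenever $x+y\le n$. Hence Lemma~\ref{stratum} applies to every stratum with $0<s<\min(x,y)$, whenever $x,y\le n$.

\begin{proof}[Proof of {\rm(E1)}]
There is no cohomology unless the charges cancel. If they do, then $|w_X|,|w_Y|\le2W$, and the cohomology in question is that of $\cL\otimes I$ on the complement of the zero section in $\fT$. Since $k\Delta\gg W$, inequality \eqref{eqsum} shows that every term has $i\gtrsim k\Delta$. In particular $i\ne0$, so strata with $A=0$ or $D=0$ have no terms. For the other strata we have $\Omega\lesssim k\Delta$. Lemma~\ref{stratum} gives $\amp\le-i/2+O(\Delta)$, which suffices because $k\gg1$.
\end{proof}

\begin{proof}[Proof of {\rm(E2)}]
The fibre is the local cohomology along the zero section and the strata with $0<s<x$. We have $w_X=w$, and we may assume $|w_Y-w|\le W$. Let $W_X$ be the number of factors of $I$ that come from $X$.

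The zero section contributes $Z^i$ with $i\ge w-W_X$, which is handled by Lemma~\ref{good}. On the other strata, \eqref{eqsum} gives $i\ge\eps'w-O(W)$ for some constant $\eps'>0$, and $\Omega/k=O(1+(w+W)/k)$. Lemma~\ref{stratum} now proves the first assertion.

Suppose $k\gg W$. If $\beta\le0$, then \eqref{eqA} gives $i\ge w/x-W_X$. If $\beta>0$, then $\beta'\ge\beta\ge1/x$, and \eqref{eqD} gives
\[
i\ge k/x+w/x-2W\ge w/x .
\]
The second assertion follows in the same way as the first.
\end{proof}

This completes the induction and proves Proposition~\ref{three}.

\section{Multiplication maps}\label{s:mult}

We return to the ring $R$. Let $\fB=\Bun_{r,e}$, with universal bundle $E$, and let $\fS\subset\fB$ be the fibre over $\Lambda$ of the map to the Picard variety. With $r_0=r/\gcd(r,e)$ and $e_0=e/\gcd(r,e)$, the polarization
\[
\theta=\lambda(E)^{r_0}\otimes(\det E_o)^{e_0}
\]
has charge zero. It descends to $\Theta$ on the semistable locus of $\fS$, whose complement has codimension at least two. So $R_k=H^0(\fS,\theta^k)$; see \cite{DN,BL}.

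The skyscraper sheaf at $\Lambda$ is the pushforward, shifted by $g$, of a family of degree zero line bundles parametrized by the $g$-dimensional dual abelian variety \cite{Mu}. Twisting by such a line bundle carries a polarization to another of the same level and charge. So by \eqref{fibre}, \emph{all our estimates remain true when a factor $\fB$ is replaced by $\fS$.}

\subsection{The coprime case}

\begin{proof}[Proof of Theorem~\ref{main3}]
Take $\cL=\theta^a\boxtimes\theta^b$ with $a,b\gg1$ and $1/2\le a/b\le2$, and let $I$ be trivial. We follow the proof of (E2), with $w=0$. Since $e$ is prime to $r$, we have $|\beta|\ge1/r$ on every stratum with $0<s<r$. By \eqref{eqA} or \eqref{eqD}, according to the sign of $\beta$, every term has $i\ge k/r$. So these strata have negative $\amp$. The zero section contributes $Z^0$, which has $\amp\le0$. Hence the restriction map in (E2) is surjective on $H^0$.

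As $P^0=\cO$, this says that $R_a\otimes R_b\to R_{a+b}$ is surjective. For $k\gg1$, apply it with $a=\lfloor m/2\rfloor k$ and $b=\lceil m/2\rceil k$, and induct on $m$.
\end{proof}

\subsection{The general case}

Strictly semistable bundles force us to allow an insertion. Let $G=\mathrm{PGL}_r$. For a representation $V$ of $G$, let $V_o$ be the associated bundle at $o$, and let $|V|$ be the largest norm of a highest weight of $V$. A \emph{twisted insertion} is an insertion tensored with any line bundle $\bigotimes(\det E_z)^{m_z}$. We omit some tensor signs.

A \emph{positive family} is a collection of complexes $\cF$ on the stacks $\fS$, for varying $(C,\Lambda,o)$, with the following two properties.
\begin{itemize}
\item There is a single $q$ such that each $\cF$ lies in degrees $0,\dots,q$, and its terms are finite sums of bundles $\theta^jV_o$ with $|j|,|V|\le q$. The number of summands is unrestricted.
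\item For each $W$ there is a single $k(W)$ such that $\amp(\cF\theta^kJ)\le0$ for all $k\ge k(W)$ and all twisted insertions $J$ of length at most $W$.
\end{itemize}
By Lemma~\ref{teleman}, the sheaves $\cO_\fS$ form a positive family. A bound is \emph{uniform} if it is the same for all members of a family.

\begin{proposition}\label{mult}
For each positive family there is a representation $V$ of $G$ with the following property. For every $W$ there is a uniform $k_1(W)$ such that the contraction map
\[
H^0(\cF\theta^aV_o)\otimes H^0(\theta^bV_o^*J)\to H^0(\cF\theta^{a+b}J)
\]
is surjective whenever $a,b\ge k_1(W)$, $1/2\le a/b\le2$, and $J$ is a twisted insertion of length at most $W$.
\end{proposition}

It is important that $V$ does not depend on $W$.

\begin{proof}
We may assume $J$ has charge zero. Let $N$ be a multiple of $r$. On $\fS\times\fB$, with universal bundles $X$ and $Y$, put
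\[
\cL=(\theta^a\boxtimes\theta^b)\otimes\big(\det Y_o\otimes(\det X_o)^{-1}\big)^{N/r}.
\]
Apply the second assertion of (E2) to each term of $\cF\boxtimes J$. The fibre of the restriction map has $\amp\le q-\eps N+O(q+1)$. Choose $N$, depending only on $r$ and $q$, to make this negative. Then
\[
H^0\big(\cL\otimes(\cF\boxtimes J)\otimes P^N(X,Y)\big)\to H^0(\cF\theta^{a+b}J)
\]
is surjective for $a,b$ large in terms of $W$.

Evaluation at $o$ gives a map $\Sym^N(X_o\otimes Y_o^*)\to P^N(X,Y)$. Its cone is built from the complexes
\[
\Sym^{N-t}(X_o\otimes Y_o^*)\otimes P^t(X,Y(-o)),\qquad1\le t\le N .
\]
We claim that each of these has negative $\amp$ after tensoring with $\cL\otimes(\cF\boxtimes J)$.

Use Lemma~\ref{split} to separate $\cF$ from the other factors. Its proof applies to $\cF$, since the error is estimated term by term and the factors $\theta^j$ change the levels by bounded amounts. We are left with an external product of $\cF$ and $P^t(X,Y(-o))$, twisted by polarizations of large level and by insertions whose length is bounded independently of $a$ and $b$. The first factor has $\amp\le0$ by positivity. The second has negative $\amp$, by (E1) with $\Delta=1$ and Lemma~\ref{good}. This proves the claim.

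So the surjection persists with $\Sym^N(X_o\otimes Y_o^*)$ in place of $P^N$. Take $V=(\C^r)^{\otimes N}\otimes\det^{-N/r}$ and use the K\"unneth formula.
\end{proof}

Put $\Gamma(\cF)=\bigoplus_{k\in\Z}H^0(\fS,\cF\theta^k)$. This is a graded $R$-module, and $\Gamma(\cO_\fS)=R$.

\begin{lemma}\label{gen}
Fix a positive family and a representation $U$ of $G$. Then $\Gamma(\cF U_o)$ and $R_+^2\,\Gamma(\cF U_o)$ agree above a uniform degree.
\end{lemma}

\begin{proof}
We need a fact from invariant theory. Let $n(w)$ be the least degree that suffices to generate the invariants of every representation $V$ of $G$ with $|V|\le w$, whatever its multiplicities. Then $n(w)$ is finite and grows polynomially in $w$. Indeed, by Weyl's polarization theorem \cite{We} we may assume that each irreducible occurs with multiplicity at most its dimension, so that $\dim V$ is polynomially bounded in $w$. For a fixed reductive group, Derksen \cite{De} bounds the degrees of the generators by a polynomial in $\dim V$ and the size of the weights.

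Fix $j$ and let $k$ be large. Use Proposition~\ref{mult} to split a section of $\cF\theta^kU_o$ into two factors of about half the degree. Split these in turn, using the proposition for $\cF$ or for $\cO_\fS$, and continue for $j$ rounds. Each round increases the norms of the representations by a bounded amount. We find that $H^0(\cF\theta^kU_o)$ is spanned by the elements $F(s_1,\dots,s_{2^j})$, where
\[
s_1\in H^0(\cF\theta^{k_1}U^1_o),\qquad s_i\in H^0(\theta^{k_i}U^i_o)\quad(i\ge2),
\]
all $k_i$ are positive, and $F:\bigotimes U^i\to U$ is $G$-equivariant. Moreover $|U^i|$ and $|U|$ are at most a number $w_j$ that grows linearly in $j$.

Choose $j$ with $2^j>4n(w_j)$. View $F$ as a multilinear invariant of the $U^i$ and $U^*$. It is a sum of products of multilinear invariants in disjoint sets of at most $n(w_j)$ arguments. In each product, at least two factors involve neither $U^1$ nor $U^*$. These two factors evaluate to elements of $R_+$.
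\end{proof}

\section{Completion of the proofs of Theorems \ref{main} and \ref{main2}}\label{s:fin}

For a graded $R$-module $N$, let $t_p(N)$ be the supremum of the degrees in which $\Tor^R_p(N,\C)$ is non-zero. If $N$ vanishes above degree $d$, then $t_p(N)\le d+t_p(\C)$.

\subsection{Bounding the syzygies}

\begin{lemma}\label{cover}
For each positive family $\cF$ there are sheaves $\cP$ and maps $\cP\to\cF$ such that:
\begin{enumerate}
\item the fibres $\cF'$ of these maps form a positive family;
\item the map $\Gamma(\cP)\to\Gamma(\cF)$ has kernel $\Gamma(\cF')$, and is surjective above a uniform degree;
\item its image lies in $R_+\Gamma(\cF)$, and the map $\Gamma(\cP)\to R_+\Gamma(\cF)$ induces zero on every $\Tor^R_p(-,\C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $V$ as in Proposition~\ref{mult}. Let $k_0\ge k_1(|V|)$ exceed the degree given by Lemma~\ref{gen} for $U=V$. Put
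\[
\cP=\bigoplus_{k_0\le a<2k_0}H^0(\cF\theta^aV_o)\otimes\theta^{-a}V_o^*,
\]
with its evaluation map to $\cF$. The fibre $\cF'$ is the complex $\cP\to\cF^0\to\dots\to\cF^q$, and it satisfies the first condition for a positive family.

Let $J$ have length at most $W$, and let $k$ be large in terms of $W$. By Proposition~\ref{mult}, a section of $\cF\theta^kJ$ is a sum of contractions with sections of $\cF\theta^aV_o$, where $a=\lfloor k/2\rfloor$. As long as $a\ge2k_0$, we can apply the proposition again, now with $V_o$ in place of $J$, to halve $a$. Hence $H^0(\cP\theta^kJ)\to H^0(\cF\theta^kJ)$ is surjective. Neither complex has higher cohomology, so $\amp(\cF'\theta^kJ)\le0$. This proves (1) and (2).

By the choice of $k_0$, each section $s\in H^0(\cF\theta^aV_o)$ used in $\cP$ can be written as $\sum f_js_j$, with $f_j\in R_+$ and $s_j\in R_+\Gamma(\cF V_o)$ homogeneous. Contraction with $s_j$ is a module map $\Gamma(V_o^*)\to R_+\Gamma(\cF)$. Multiplication by $f_j$ kills $\Tor^R_p(-,\C)$, and (3) follows.
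\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We prove the following by induction on $p$: for every positive family, $t_p(N)$ is uniformly bounded over all graded modules $N$ with
\[
R_+\Gamma(\cF)\subset N\subset\Gamma(\cF).
\]
The statement for $p=-1$ is vacuous. The statement for $p-1$, applied to $\cF=\cO_\fS$, bounds $t_p(\C)$, because $t_p(\C)=t_{p-1}(R_+)$ for $p\ge1$. It thus implies the theorem for $p$.

Take $\cP$ and $\cF'$ from Lemma~\ref{cover}, and let $N'\subset N$ be the image of $\Gamma(\cP)$. Consider the maps
\[
\Tor_p^R(\Gamma(\cP),\C)\to\Tor_p^R(N',\C)\to\Tor_p^R(N,\C).
\]
The first is surjective above degree $t_{p-1}(\Gamma(\cF'))$, which is bounded by induction. The second is surjective above degree $t_p(N/N')$. This is bounded because $N/N'$ vanishes above a uniform degree and $t_p(\C)$ is bounded. The composite is zero by Lemma~\ref{cover}(3). So $t_p(N)$ is uniformly bounded.
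\end{proof}

\subsection{Property $N_p$}

\begin{proof}[Proof of Theorem~\ref{main2}]
Let $n=\tau(r,1)$ and $h=n\cdot n!$. Any monomial of degree at least $h$ in the generators of $R$ has a factor of degree $n!$. So the Veronese subring $R'=\bigoplus R_{hk}$ is generated in degree one. The proof of Theorem~\ref{main} applies without change to $\theta^h$. Hence there is an integer $b\ge1$, depending only on $r$ and $p$, with $t_i(\C)\le b$ over $R'$ for all $i\le p+1$. We now work over $R'$, and show that its $d$th Veronese subring satisfies $N_p$ for all $d\ge\max(1,pb)$.

Put $N_0=R'$ and
\[
N_{j+1}=\ker\big(R'_d\otimes N_j\to N_j(d)\big).
\]
We claim that $t_i(N_j)\le jb$ whenever $i+j\le p$. This is clear for $j=0$. If it holds for $j<p$, then $N_j$ is generated in degrees at most $jb$, so the cokernel of the displayed map vanishes in degrees at least $jb$. The two long exact sequences for $\Tor$ then give the claim for $j+1$.

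The module $N_j\subset(R'_d)^{\otimes j}\otimes R'$ is the common kernel of the $j$ multiplication maps. Its skew-invariant part is the module of Koszul cycles in $\bigwedge^jR'_d\otimes R'$. This is a direct summand, so for $j\le p$ it is generated in degrees at most $d$. Therefore every cycle in $\bigwedge^jR'_d\otimes R'_{qd}$ with $q\ge2$ is an $R'_d$-linear combination of cycles in $\bigwedge^jR'_d\otimes R'_{(q-1)d}$. Since $R'_d$ annihilates Koszul homology, such a cycle is a boundary. This is property $N_p$ for $\Theta^{hd}$, and we may take $m(r,p)=h\max(1,pb)$.
\end{proof}

\begin{thebibliography}{HMSV2}

\bibitem[Abe]{Abe} T.~Abe, \emph{Projective normality of the moduli space of rank 2 vector bundles on a generic curve}, Trans. Amer. Math. Soc. 362 (2010).

\bibitem[BDF]{BDF} M.~Ballard, C.~Diemer and D.~Favero, \emph{Kernels from compactifications}, arXiv:1710.01418.

\bibitem[Be]{Be} A.~Beauville, \emph{Fibr\'es de rang deux sur une courbe, fibr\'e d\'eterminant et fonctions th\^eta, II}, Bull. Soc. Math. France 119 (1991).

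\bibitem[BL]{BL} A.~Beauville and Y.~Laszlo, \emph{Conformal blocks and generalized theta functions}, Comm. Math. Phys. 164 (1994).

\bibitem[De]{De} H.~Derksen, \emph{Polynomial bounds for rings of invariants}, Proc. Amer. Math. Soc. 129 (2001).

\bibitem[DN]{DN} J.-M.~Dr\'ezet and M.~S.~Narasimhan, \emph{Groupe de Picard des vari\'et\'es de modules de fibr\'es semi-stables sur les courbes alg\'ebriques}, Invent. Math. 97 (1989).

\bibitem[EL]{EL} L.~Ein and R.~Lazarsfeld, \emph{Syzygies and Koszul cohomology of smooth projective varieties of arbitrary dimension}, Invent. Math. 111 (1993).

\bibitem[EP]{EP} E.~Esteves and M.~Popa, \emph{Effective very ampleness for generalized theta divisors}, Duke Math. J. 123 (2004).

\bibitem[GR]{GR} D.~Gaitsgory and N.~Rozenblyum, \emph{A study in derived algebraic geometry, Vol.~II}, Amer. Math. Soc., 2017.

\bibitem[HL]{HL} D.~Halpern-Leistner, \emph{Remarks on $\Theta$-stratifications and derived categories}, arXiv:1502.03083.

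\bibitem[HMSV1]{HMSV8} B.~Howard, J.~Millson, A.~Snowden and R.~Vakil, \emph{The ring of projective invariants of eight points on the line via representation theory}, arXiv:0809.1233.

\bibitem[HMSV2]{HMSV} B.~Howard, J.~Millson, A.~Snowden and R.~Vakil, \emph{The ideal of relations for the ring of invariants of $n$ points on the line}, J. Eur. Math. Soc. 14 (2012).

\bibitem[Ka]{Ka} M.~Kapranov, \emph{On the derived categories of coherent sheaves on some homogeneous spaces}, Invent. Math. 92 (1988).

\bibitem[La]{La} Y.~Laszlo, \emph{\`A propos de l'espace des modules de fibr\'es de rang 2 sur une courbe}, Math. Ann. 299 (1994).

\bibitem[LB]{LB} \emph{Linear bounds for generalized theta functions}, preprint, arXiv:2612.46892.

\bibitem[Ma1]{Ma1} C.~Manon, \emph{The algebra of conformal blocks}, arXiv:0910.0577.

\bibitem[Ma2]{Ma2} C.~Manon, \emph{The algebra of $SL_3(\C)$ conformal blocks}, arXiv:1206.2535.

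\bibitem[Mu]{Mu} S.~Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. 81 (1981).

\bibitem[NR]{NR} M.~S.~Narasimhan and S.~Ramanan, \emph{$2\theta$-linear systems on abelian varieties}, in Vector bundles on algebraic varieties, Oxford Univ. Press, 1987.

\bibitem[Pa]{Pa} G.~Pareschi, \emph{Syzygies of abelian varieties}, J. Amer. Math. Soc. 13 (2000).

\bibitem[Po1]{Po1} M.~Popa, \emph{Verlinde bundles and generalized theta linear series}, Trans. Amer. Math. Soc. 354 (2002).

\bibitem[Po2]{Po2} M.~Popa, \emph{Generalized theta linear series on moduli spaces of vector bundles on curves}, arXiv:0712.3192.

\bibitem[PR]{PR} M.~Popa and M.~Roth, \emph{Stable maps and Quot schemes}, Invent. Math. 152 (2003).

\bibitem[Sch]{Sch} S.~Schieder, \emph{Picard--Lefschetz oscillators for the Drinfeld--Lafforgue--Vinberg degeneration for $\mathrm{SL}_2$}, Duke Math. J. 167 (2018).

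\bibitem[Te]{Te} C.~Teleman, \emph{Borel--Weil--Bott theory on the moduli stack of $G$-bundles over a curve}, Invent. Math. 134 (1998).

\bibitem[TW]{TW} C.~Teleman and C.~Woodward, \emph{The index formula for the moduli of $G$-bundles on a curve}, Ann. of Math. 170 (2009).

\bibitem[Th]{Th} M.~Thaddeus, \emph{Stable pairs, linear systems and the Verlinde formula}, Invent. Math. 117 (1994).

\bibitem[We]{We} H.~Weyl, \emph{The classical groups}, Princeton Univ. Press, 1939.

\end{thebibliography}

\end{document}
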